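# Explicit equations for the Jacobian locus in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** To each point of a theta divisor we attach a cubic form, built from the first three derivatives of the theta function. We prove that a principally polarized abelian variety of dimension $g\ge4$ is the Jacobian of a smooth curve if and only if these cubics span a nonzero space of dimension at most $5g-5$. This gives explicit determinantal solutions of the Schottky problem among indecomposable varieties, by modular forms of weight $O(g^5)$ and by polynomials of degree $O(g^44^g)$ in the classical theta constants. A second explicit family of polynomials in theta constants cuts out exactly the closure of the Jacobian locus.

## 1. Introduction

Throughout, $g\ge4$. For $\tau$ in the Siegel space $\mathcal H_g$ put $V=\mathbb C^g$, $L=\mathbb Z^g+\tau\mathbb Z^g$ and $A=V/L$. Write $\tau[p]=p^t\tau p$. For $m=(m',m'')\in\{0,1\}^{2g}$ let
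$$\theta_m(z)=\sum_{p\in\mathbb Z^g+m'/2}\exp\big(\pi i\,\tau[p]+2\pi i\,p\cdot(z+m''/2)\big).$$
Put $\theta=\theta_0$ and $\Theta=\{\theta=0\}\subset A$. The numbers $\theta_m(0)$ are the *theta constants*.

Let $\mathcal J_g\subset\mathcal H_g$ be the set of period matrices of smooth curves. Let $\mathcal D_g$ be the set where $(A,\Theta)$ is decomposable, that is, a nontrivial polarized product. The classical, or strong, Schottky problem asks for explicit polynomials in the theta constants whose zero set is $\overline{\mathcal J_g}$.

### Previous results

* For $g=4$ the problem was solved by Schottky, Igusa and Freitag.
* For general $g$, van Geemen [vG] and Donagi [Do] gave *weak* solutions, meaning loci that have the Jacobian locus as one irreducible component. Farkas, Grushevsky and Salvati Manni [FGS] gave an explicit weak solution, of degree $2^{3\cdot2^{g-4}+1}$.
* Jacobians are characterized by the existence of an auxiliary object: a solution of the KP equation [Sh], a trisecant [Kr], a curve summand of $\Theta$ [Sc], or a curve in the base locus of $\Gamma_{00}$ [GS].
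* Grushevsky [G] described a finite procedure that turns the KP equation into polynomial equations. Its degree bound has leading growth $2^{2g^2}$, and it gives no formulas.

The strong problem is stated as open for every $g\ge5$ in [GX] and [FS].

### New results

For a holomorphic function $f(z_1,\dots,z_g)$, denote partial derivatives by subscripts. Given $\eta\in\mathbb C^g$, put
$$B_f=\begin{pmatrix}0&(f_j)\\ (f_i)&(f_{ij})\end{pmatrix},\qquad (v_0,v_1,\dots,v_g)^t=\operatorname{adj}(B_f)\,(0,\eta_1,\dots,\eta_g)^t .$$
Define a cubic form in $\eta$ by
$$T_f(z;\eta)=\sum_{i,j,k=1}^g f_{ijk}v_iv_jv_k+3v_0\sum_{i,j=1}^g f_{ij}v_iv_j=\sum_{|\alpha|=3}T_{f,\alpha}(z)\,\eta^\alpha .$$
Let $r(A)$ be the dimension of the span of the cubics $T_\theta(y;\cdot)$, where $y$ runs over the zeros of $\theta$.

**Theorem 1.**

* *If $(A,\Theta)$ is decomposable, then $r(A)=0$.*
* *If it is the Jacobian of a hyperelliptic curve, then $r(A)=3g-2$.*
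* *If it is the Jacobian of a non-hyperelliptic curve, then $r(A)=5g-5$.*
* *In all other cases $r(A)\ge 6g-8>5g-5$.*

The number $r(A)$ can be read off at the origin. Put $D_{ij}=f_i\partial_j-f_j\partial_i$ and $N=2g^2(3g+1)$. Define the finite matrix
$$\mathcal S(f)=\Big(\big(D_{i_1j_1}\cdots D_{i_nj_n}T_{f,\alpha}\big)(0)\Big).$$
Its columns are indexed by $\alpha$, and its rows by the words in the $D_{ij}$ of length $0\le n\le N$. Its entries are integer polynomials in the derivatives of $f$ at $0$.

**Theorem 2.** *(a) Let $m$ be an odd characteristic with $d\theta_m(0)\neq0$; one always exists. Then $\operatorname{rank}\mathcal S(\theta_m)=r(A)$. Hence*
$$\tau\in\mathcal J_g\iff 0<\operatorname{rank}\mathcal S(\theta_m)\le 5g-5 .$$
*(b) The minors of size $5g-4$, normalized as in §4, are modular forms for $\Gamma_g(4,8)$ of weight less than $30g^4(g+2)$. Their common zero set is exactly $\mathcal J_g\cup\mathcal D_g$.*

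**Theorem 3.** *Formula (10) defines finite sets $\mathcal F$ and $\mathcal G$ of homogeneous polynomials in the theta constants, with rational coefficients and of degree less than $300g^44^g$. Their zero sets in $\mathcal H_g$ are $\mathcal J_g\cup\mathcal D_g$ and $\mathcal D_g$ respectively. Thus $\tau$ is the period matrix of a smooth curve if and only if all members of $\mathcal F$ vanish at $\tau$ and some member of $\mathcal G$ does not.*

**Theorem 4.** *The maximal minors of the matrices $\mathcal M_x$ of §6 are homogeneous polynomials in the theta constants whose common zero set in $\mathcal H_g$ is exactly $\overline{\mathcal J_g}$.*

Theorems 1–3 are the main results, and they use no integrable systems. Theorem 4 also decides which decomposable points are limits of Jacobians. It is an elimination argument based on Krichever's theorem, and its degree bound is the larger $2^{O(g^5)}$. All these statements are set-theoretic.

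### Method and credit

The cubic $T_\theta$ is, up to a factor, the third derivative of the support function $h$ of $\Theta$. The derivatives of $h$ form a graded module over a polynomial ring. We show that the associated primes of this module define nondegenerate projective varieties, and that a curve occurs among them only for Jacobians.

The translation structure of Jacobian theta divisors goes back to Lie and Wirtinger; see [Li]. McCrory, Shifrin and Varley [MSV] used the cubic terms of odd theta functions to construct modular forms vanishing on $\mathcal J_g$. Proposition 3.3 is modelled on the Fantappiè and Abel–Radon transforms; compare [HP]. Proposition 3.4 is a variant of a result of Grushevsky and Shatsila [GS, Prop. 11], and the proof we include is essentially theirs.

## 2. The support function

### A local computation

Near a smooth point of $\{f=0\}$, consider the map $(s,y)\mapsto\xi=s\,df(y)$ from $\mathbb C^*\times\{f=0\}$ to $V^*$. Differentiating along an arc gives
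$$f'(\dot y)=0,\qquad \dot\xi=\dot s f'+s f''(\dot y,\cdot). \tag{1}$$
Equivalently, $B_f(\dot s,s\dot y)^t=(0,\dot\xi)^t$. So the map is a local isomorphism exactly where $\Delta=\det B_f\ne0$.

There we regard $y$ as a function of $\xi$ and define the *support function* $h(\xi)=\xi(y)$. Since $\xi(dy)=0$, we have $\partial h/\partial\xi_i=y_i$.

**Lemma 2.1.** $\ \partial_\eta^3h=-T_f(y;\eta)/(s^2\Delta^3)$.

*Proof.* Take $\dot\xi=\eta$ constant, so that $(v_0,v)=\Delta\cdot(\dot s,s\dot y)$. Differentiate (1) again, and evaluate the second equation on $\dot y$:
$$f'(\ddot y)=-f''(\dot y,\dot y),\qquad sf''(\dot y,\ddot y)=-2\dot sf''(\dot y,\dot y)-sf'''(\dot y,\dot y,\dot y).$$
Hence
$$\partial_\eta^3h=\eta(\ddot y)=\dot sf'(\ddot y)+sf''(\dot y,\ddot y)=-3\dot sf''(\dot y,\dot y)-sf'''(\dot y,\dot y,\dot y).\qquad\square$$

Multiplying $f$ by a unit $\varepsilon$ leaves $h$ unchanged, divides $s$ by $\varepsilon$, and multiplies $\Delta|_{f=0}$ by $\varepsilon^{g+1}$. Therefore
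$$T_{\varepsilon f}=\varepsilon^{3g+1}T_f\quad\text{on }\{f=0\}. \tag{2}$$
This is a polynomial identity in the jets of $f$ and $\varepsilon$, so it also holds where $\Delta=0$. In particular the $T_{\theta,\alpha}$ are sections of $\mathcal O_\Theta((3g+1)\Theta)$, and $r(A)$ is the dimension of their span.

For $W\in GL_g(\mathbb C)$ the definition gives
$$T_{f\circ W}(z;\eta)=(\det W)^6\,T_f(Wz;W^{-t}\eta). \tag{3}$$

Suppose $A$ is decomposable. At a general point of each component of $\Theta$ there is a local equation $f$ independent of one linear coordinate, say $z_g$. Then only the $(g,g)$ entry of $\operatorname{adj}B_f$ can be nonzero, so $T_f=0$. Thus $r(A)=0$.

### The module of derivatives

For the rest of §§2–3, $(A,\Theta)$ is indecomposable. We use the following known facts.

* **(F1)** $\Theta$ is irreducible and normal [EL], and its Gauss map is dominant [BL, §4.4].
* **(F2)** For a resolution $\widetilde\Theta\to\Theta$, pullback gives $\operatorname{Pic}^0A\cong\operatorname{Pic}^0\widetilde\Theta$. Equivalently, $\widetilde\Theta\to A$ is an Albanese map [Sc, Lemma 7].
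* **(F3)** $H^0(\mathcal O_\Theta(\Theta))=\{\partial_U\theta:U\in V\}$. For $a\neq0$ in $A$, the space $H^0(\mathcal O_\Theta(\Theta_a))$ is spanned by $\theta(z-a)$, where $\Theta_a=\Theta+a$. Both follow from the restriction sequence.
* **(F4)** If $\Theta=C+Y$ for a curve $C$ and a subvariety $Y$ of dimension $g-2$, then $(A,\Theta)$ is the Jacobian of a smooth curve [Sc, Theorem 1].

By (F1) there is a dense Zariski open cone $\Omega\subset V^*\setminus\{0\}$ such that
$$\pi:\ \Lambda=\{(y,\xi)\in\Theta_{\rm sm}\times\Omega:\ \xi|_{T_y\Theta}=0\}\longrightarrow\Omega$$
is a finite étale cover. The variety $\Lambda$ is irreducible, and $\Lambda/\mathbb C^*$ is open in $\Theta$.

The Hessian $H=(\partial y_i/\partial\xi_j)$ of $h$ is a symmetric matrix of regular functions on $\Lambda$. At $(y,\xi)$ its image is $T_y\Theta=\ker\xi$, so its kernel is $\mathbb C\xi$.

Let $S=\operatorname{Sym}V^*=\mathbb C[z_1,\dots,z_g]$ act on functions on $\Lambda$ by $z_i\mapsto\partial/\partial\xi_i$. A linear form $\eta\in V^*$ acts as $\partial_\eta$. Put
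$$M=\bigoplus_{d\ge2}M_d,\qquad M_d=S_d\cdot h .$$
This is a nonzero graded $S$-module, generated by the entries of $H$. Elements of $M_d$ are regular functions on $\Lambda$, homogeneous of degree $1-d$ in $\xi$. By Lemma 2.1,
$$r(A)=\dim M_3 .$$
We regard $S$ as the coordinate ring of $\mathbb P(V)$, the space of lines in $V$.

**Lemma 2.2.** *If $A$ is the Jacobian of a curve $C$, then $P\cdot h=0$ for every homogeneous $P$ vanishing on the canonical image of $C$.*

*Proof.* Let $\omega_1,\dots,\omega_g$ be the basis of differentials corresponding to the coordinates on $V$. Identify $\xi$ with $\sum\xi_i\omega_i$. By Riemann's theorem, near a general point of $\Lambda$,
$$y_i=\text{const}+\sum_{a=1}^{g-1}\int^{p_a}\omega_i,$$
where $p_1,\dots,p_{g-1}$ are simple zeros of $\xi$. Differentiating $\xi(p_a)=0$ gives $H_{ij}=-\sum_a\operatorname{Res}_{p_a}(\omega_i\omega_j/\xi)$. Differentiating under the residue gives, for $P\in S_d$ with $d\ge2$,
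$$P\cdot h=(-1)^{d-1}(d-2)!\sum_a\operatorname{Res}_{p_a}\frac{P(\omega_1,\dots,\omega_g)}{\xi^{d-1}}.\qquad\square$$

## 3. Proof of Theorem 1

**Proposition 3.1.** *Every element of $M$ has trace zero under $\pi$. Every nonzero linear form $\eta$ acts injectively on $M$.*

*Proof.* Let $K=\mathbb C(\Omega)\subset E=\mathbb C(\Lambda)$, and let $E_0\subset E$ be the kernel of $\partial_\eta$. Choose a linear function $x$ on $V^*$ with $\partial_\eta x=1$. Then $x$ is transcendental over $E_0$, and $E'=E_0(x)$ contains $K$. Let $\Lambda\xrightarrow{q}\Lambda'\to\Omega$ be the corresponding intermediate étale cover.

Define $\sigma:\Lambda'\to A$ by summing $y$ over the fibres of $q$. Since $A$ contains no rational curves, $A(E_0(x))=A(E_0)$. Thus $\partial_\eta\sigma=0$.

The map $\sigma\circ q$ is constant on $\mathbb C^*$-orbits, so it defines a rational map $\Theta\dashrightarrow A$. By (F2), $\sigma\circ q=\varphi(y)+\text{const}$ for an endomorphism $\varphi$ of $A$. Differentiating in $\xi$ gives
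$$\operatorname{Tr}_{E/E'}H=\varphi H .$$

The left side has image in $\ker\xi$, because every branch of $H$ does. So $\varphi$ preserves the hyperplane $\ker\xi$ for every $\xi\in\Omega$, and hence $\varphi$ is a scalar $c$. Now $\partial_\eta\sigma=0$ says $cH\eta=0$. But $H\eta\ne0$ when $\xi\notin\mathbb C\eta$, so $c=0$.

Traces commute with derivatives. Therefore $\operatorname{Tr}_{E/E'}$ kills $M$, and so does $\operatorname{Tr}_{E/K}$. Finally, if $u\in M$ and $\partial_\eta u=0$, then $u\in E'$. Hence $[E:E']u=\operatorname{Tr}_{E/E'}u=0$. $\square$

Fix an associated prime $\mathfrak p=\operatorname{Ann}(u)$ of $M$, with $0\ne u\in M$ homogeneous. By Proposition 3.1, $\mathfrak p$ contains no nonzero linear form. So it defines an irreducible nondegenerate variety $Z\subset\mathbb P(V)$, necessarily of positive dimension.

If $P\cdot h=0$, then $P\cdot u=0$. Therefore
$$r(A)\ge H_Z(3), \tag{4}$$
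where $H_Z$ denotes the Hilbert function.

**Lemma 3.2.** *If $\dim Z\ge2$, then $H_Z(3)\ge6g-8$.*

*Proof.* A general hyperplane section $Z'\subset\mathbb P^{g-2}$ is irreducible and nondegenerate. Its coordinate ring is a domain, so Hopf's lemma on bilinear maps without zero divisors gives $H_{Z'}(d)\ge d(g-2)+1$. Also $H_Z(d)-H_Z(d-1)\ge H_{Z'}(d)$. Sum over $0\le d\le3$. $\square$

For $U\in\mathbb P(V)$, let $U^\perp\subset V^*$ be its annihilator and put $\Lambda_U=\pi^{-1}(U^\perp\cap\Omega)$.

**Proposition 3.3.** *If $Z$ is a curve, then $\Lambda_U$ is disconnected for infinitely many $U\in Z$.*

*Proof.* Assume the contrary. Call $U\in Z$ *good* if it is a smooth point and $\Lambda_U$ is nonempty and connected. All but finitely many points are good. We will show that $u=0$.

*Step 1: a family of linear functionals.* Let $u$ have degree $-k$ in $\xi$, so $k\ge1$. For $\lambda=(y,\xi)\in\Lambda$, view $\xi$ as a linear form on $V$ and put
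$$R_\xi=\Gamma\big(Z\setminus\{\xi=0\},\mathcal O(-k)\big)=\big((S/\mathfrak p)[1/\xi]\big)_{-k}.$$
Define $\ell_\lambda:R_\xi\to\mathbb C$ by
$$\ell_\lambda\Big(\frac P{\xi^{k+d}}\Big)=c_d\,(P\cdot u)(\lambda),\qquad P\in S_d,\quad c_d=\frac{(-1)^d(k-1)!}{(k+d-1)!}.$$
This is well defined. Indeed, $\mathfrak p$ kills $u$, Euler's identity gives $((\xi P)\cdot u)(\lambda)=-(k+d)(P\cdot u)(\lambda)$, and $c_d=-(k+d)c_{d+1}$.

Let $\lambda$ and $P$ vary holomorphically in one parameter, and put $F=P/\xi^{k+d}$. Then
$$\big(\ell_\lambda(F)\big)^{\displaystyle\cdot}=\ell_\lambda(\dot F), \tag{5}$$
since both sides equal $c_d\big((\dot P+\dot\xi P)\cdot u\big)(\lambda)$.

*Step 2: sections with a single pole.* Let $U$ be good and let $F\in\Gamma(Z\setminus\{U\},\mathcal O(-k))$. For large $d$ and $\xi\in U^\perp$, the section $\xi^{k+d}F$ lies in $H^0(Z,\mathcal O(d))=(S/\mathfrak p)_d$ and depends polynomially on $\xi$.

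So (5) applies with $\dot F=0$, and $\ell_\lambda(F)$ is constant on the connected manifold $\Lambda_U$. Its sum over a fibre of $\pi$ is zero by Proposition 3.1. Hence $\ell_\lambda(F)=0$ for all $\lambda\in\Lambda_U$.

*Step 3: a residue formula.* Let $\Omega'\subset\Omega$ be the dense open set of those $\xi$ that meet $Z$ transversally in good points $U_1,\dots,U_n$. For $F\in R_\xi$, let $[F]_i\in H^1(Z,\mathcal O(-k))$ be the class of its principal part at $U_i$.

Since $Z\setminus\{U_i\}$ is affine, every class in $H^1$ comes from a principal part at $U_i$. The exact sequence of principal parts then shows that
$$R_\xi\longrightarrow\Big\{(e_i)\in H^1(Z,\mathcal O(-k))^n:\ \sum e_i=0\Big\},\qquad F\mapsto([F]_i)_i, \tag{6}$$
is surjective, with kernel $\sum_i\Gamma(Z\setminus\{U_i\},\mathcal O(-k))$.

By Step 2, $\ell_\lambda$ kills this kernel. By Serre duality there are unique $\beta_i(\lambda)\in H^0(Z,\omega_Z(k))$ such that
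$$\ell_\lambda(F)=\sum_i\operatorname{Res}_{U_i}(F\beta_i)\ \text{ for all }F\in R_\xi,\qquad\sum_i\beta_i=0. \tag{7}$$

*Step 4: the $\beta_i$ vanish.* Near a given $\lambda$, finitely many sections $P/\xi^{k+d}$ with fixed $P$ span the target of (6). The residues in (7) are integrals over fixed small circles. Hence the $\beta_i$ depend holomorphically on $\lambda$.

Differentiate (7) and use (5). This gives $\sum_i\operatorname{Res}_{U_i}(F\dot\beta_i)=0$ for all $F$, and $\sum_i\dot\beta_i=0$. By uniqueness, $\dot\beta_i=0$. So $(\lambda,U_i)\mapsto\beta_i(\lambda)$ is locally constant on
$$I=\{(\lambda,U)\in\pi^{-1}(\Omega')\times Z:\ \xi(U)=0\}.$$

The variety $I$ is smooth of pure dimension $g$. Its nonempty fibres over $Z$ are open subsets of the $\Lambda_U$ with $U$ good, so they are irreducible of dimension $g-1$. Thus every connected component of $I$ dominates $Z$, and there is only one component.

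So the $\beta_i$ are all equal. Their sum is zero, so they vanish. Then $u(\lambda)=\ell_\lambda(\xi^{-k})=0$ on a dense set, a contradiction. $\square$

**Proposition 3.4** (compare [GS, Prop. 11]). *If $\Lambda_U$ is disconnected for infinitely many $U\in\mathbb P(V)$, then $(A,\Theta)$ is the Jacobian of a smooth curve.*

*Proof.* For such $U$, the divisor of $\partial_U\theta$ on $\Theta$ has at least two components that dominate $\mathbb P(U^\perp)$ under the Gauss map. Write this divisor as $Y_U+Y'_U$, where $Y_U$ is one of these components.

The strict transforms of the $Y_U$ on $\widetilde\Theta$ are components of members of a fixed linear system. So they have bounded degree and lie in finitely many algebraic equivalence classes. Restrict to an infinite set $\mathcal U$ on which the class is constant. By (F2) there are points $a_U\in A$ such that, for $U,U'\in\mathcal U$,
$$Y_U+Y'_{U'}\in\big|\mathcal O_\Theta(\Theta_{a_U-a_{U'}})\big|.$$

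Suppose $a_U=a_{U'}$. By (F3) the Gauss image of this divisor lies in a single hyperplane, which forces $U=U'$. So the $a_U$ are distinct. The second part of (F3) now gives
$$Y_U-a_U+a_{U'}\subset\Theta .$$
The Zariski closure of $\{a_{U'}\}$ contains an irreducible curve $C$, and $(Y_U-a_U)+C\subset\Theta$ for all $U\in\mathcal U$.

If this inclusion is strict, then $Y_U$ is invariant under the abelian subvariety generated by $C-C$. The tangent space of that subvariety is then annihilated by $U^\perp$, so it is the line $U$. This happens for at most one $U$. For any other $U\in\mathcal U$ we have equality, and (F4) applies. $\square$

*Proof of Theorem 1.* The decomposable case was treated in §2.

If $A$ is indecomposable and not a Jacobian, then $\dim Z\ge2$ by Propositions 3.3 and 3.4. So $r(A)\ge6g-8$ by (4) and Lemma 3.2.

If $A$ is a Jacobian, Lemma 2.2 shows that $Z$ lies in the canonical image, and hence equals it. Lemma 2.2 and (4) then give $r(A)=H_Z(3)$. This is $3g-2$ for a rational normal curve. For a non-hyperelliptic canonical curve it is $5g-5$, by Max Noether's theorem. $\square$

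## 4. Proof of Theorem 2

We need a polynomial bound for orders of vanishing along $\Theta$.

**Proposition 4.1.** *Let $(A,\Theta)$ be indecomposable, let $y\in\Theta$ be a smooth point, and let $n\ge2$. A nonzero section of $\mathcal O_\Theta(n\Theta)$ vanishes at $y$ to order $\nu\le2g^2n$.*

*Proof.* Every divisor in $|k\Theta|$ has multiplicity at most $kg$ at every point [EL, Prop. 3.5]. Let $b$ be the blow-up of $A$ at $0$, with exceptional divisor $\mathcal E$, and fix a rational number $c>g$.

The class $b^*\Theta-c\mathcal E$ is not pseudoeffective. Otherwise $b^*\Theta-c'\mathcal E$ would be big for $g<c'<c$, contradicting the multiplicity bound. By [BDPP, Theorem 2.2], the pseudoeffective cone is dual to the cone generated by images of general complete intersection curves on birational models. So, given any proper closed subset of $A$, there is an irreducible curve $C$ not contained in it with
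$$\Theta\cdot C<c\operatorname{mult}_0C .$$

Since $H^1(A,(n-1)\Theta)=0$, our section lifts to $A$. Let $D$ be the divisor of a lift. Then $Y=\Theta\cap D$ has dimension $g-2$. Choose curves as above, first $C_2\not\subset Y-y$ and then $C_1\not\subset Y-y-C_2$. On the product of their normalizations define
$$\phi:\widetilde C_1\times\widetilde C_2\to A,\qquad \phi(x_1,x_2)=y+x_1+x_2 .$$

By the choice of $C_1$, the set $\phi^{-1}(Y)$ lies in finitely many fibres $\{x_1\}\times\widetilde C_2$. By the choice of $C_2$, it meets each fibre with $x_1$ above $0$ in a finite set. So the points above $(0,0)$ are isolated in $\phi^{-1}(Y)$.

At such a point, let $e_1,e_2$ be the multiplicities of the two branches, and let $t_1,t_2$ be local parameters. The maximal ideal $\mathfrak m_y$ pulls back into $\mathfrak q=(t_1^{e_1},t_2^{e_2})$. The ideal of $\Theta\cap D$ at $y$ is generated by one element of $\mathfrak m_y$ and one of $\mathfrak m_y^\nu$. Hence the local intersection number of $\phi^*\Theta$ and $\phi^*D$ is at least $\nu\,e(\mathfrak q)=\nu e_1e_2$.

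The sum of these local numbers is at most $\phi^*\Theta\cdot\phi^*D$. To see this, replace $\Theta$ and $D$ by small general translates. The intersection becomes finite, and isolated contributions are conserved.

The Castelnuovo–Severi inequality on a product of curves now gives
$$\nu\operatorname{mult}_0C_1\operatorname{mult}_0C_2\le n(\phi^*\Theta)^2\le2n(\Theta\cdot C_1)(\Theta\cdot C_2).$$
Hence $\nu<2nc^2$. Let $c\to g$. $\square$

**Corollary 4.2.** *Let $f(z)=\varepsilon(z)\theta_m(Wz)$, with $m$ odd, $\varepsilon$ a unit and $W$ any $g\times g$ matrix. Then $\operatorname{rank}\mathcal S(f)\le r(A)$. Equality holds if $W$ is invertible and $d\theta_m(0)\ne0$.*

*Proof.* By continuity we may assume $W$ is invertible. The divisor of $\theta_m$ is a translate of $\Theta$ through $0$. By (2) and (3), the $T_{f,\alpha}$ span a space of dimension at most $r(A)$ modulo $f$. Since $D_{ij}f=0$, every linear relation among them modulo $f$ is a relation among the columns of $\mathcal S(f)$. This proves the inequality.

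For equality we may assume $A$ is indecomposable. Then the span modulo $f$ has dimension exactly $r(A)$. A nonzero element of it vanishes on $\{f=0\}$ to some order $\nu\le N$ at $0$, by Proposition 4.1. The vectors $D_{ij}(0)$ span the tangent space of $\{f=0\}$. So some word of length $\nu$, applied to this element, is nonzero at $0$. $\square$

By Lefschetz's theorem the $\theta_m$ embed $V/2L$ in projective space. So the gradients at $0$ of the odd $\theta_m$ span $V^*$, and some even theta constant is nonzero. Together with Theorem 1, this proves Theorem 2(a).

For (b), give a derivative of $f$ of order $k$ the *grade* $k$. Then $v_1,\dots,v_g$ have grade $2g-2$, $v_0$ has grade $2g-1$, and $T_f$ has grade $6g-3$. Each $D_{ij}$ adds $2$. So each minor of size at most $5g-4$ is homogeneous in $f$ and has a pure grade
$$w\le(5g-4)(6g-3+2N)<60g^4-2. \tag{8}$$

Choose odd characteristics $m_1,\dots,m_g$ and an even characteristic $m_0$. Let $G$ be the matrix with rows $d\theta_{m_i}(0)$, $1\le i\le g$. Put
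$$W=\theta_{m_0}(0)\operatorname{adj}G,\qquad f(z)=\theta_{m_1}(Wz)/\theta_{m_0}(Wz).$$
The factor $\theta_{m_0}(0)$ in $W$ clears all denominators, so the Taylor coefficients of $f$ are holomorphic in $\tau$.

Let $\gamma=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)\in\Gamma_g(4,8)$. The transformation law [Ig] reads
$$\theta_m(\gamma\tau,(C\tau+D)^{-t}z)=j\,e^{q(z)}\theta_m(\tau,z).$$
Here $q$ is a quadratic form, $j^2=\det(C\tau+D)$, and neither $q$ nor $j$ depends on $m$. It follows that $W(\gamma\tau)=j^{g+2}(C\tau+D)^{-t}W(\tau)$, and hence $f(\gamma\tau,z)=f(\tau,j^{g+2}z)$.

So a minor of grade $w$ is a modular form of weight $w(g+2)/2$, with the theta multiplier when this weight is half-integral. The forms of Theorem 2(b) are
$$\theta_{m_0}(0)\cdot\det G\cdot\big(\text{a minor of size }5g-4\text{ of }\mathcal S(f)\big),$$
for all choices of $m_0,\dots,m_g$. By (8) their weights are less than $30g^4(g+2)$. At each $\tau$ some choice has $\theta_{m_0}(0)\det G\ne0$. Corollary 4.2 and Theorem 1 identify their zero set as $\mathcal J_g\cup\mathcal D_g$. $\square$

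## 5. Proof of Theorem 3

It remains to replace derivatives by theta constants.

### Riemann's relations

For $u\in(\mathbb Z/4)^g$ put
$$\vartheta_u(z)=\sum_{p\equiv u\ (4)}e^{\pi i(\tau[p]/4+p\cdot z)},\qquad t_u=\vartheta_u(0).$$
Then $\vartheta_u(-z)=\vartheta_{-u}(z)$ and $\theta_m=\sum_{u\equiv m'\,(2)}i^{u\cdot m''}\vartheta_u$. By Fourier inversion, each $t_u$ is a rational linear combination of the even theta constants.

The vector $\vartheta=(\vartheta_u)$ embeds $A'=V/2L$ in $\mathbb P^{4^g-1}$ by the fourth power of a principal polarization. This embedding is projectively normal, and its ideal is generated by quadrics (Koizumi, Mumford, Kempf; see [BL, §§7.3–7.4]).

For $\chi\in\{0,1\}^g$ and integer vectors $a\equiv b\pmod 2$, define
$$[X,Y]^\chi_{a,b}=\sum_{e\in\{0,1\}^g}(-1)^{\chi\cdot e}X_{(a+b)/2+2e}\,Y_{(a-b)/2+2e},$$
$$\psi_a^\chi(z)=\sum_{n\in\mathbb Z^g}(-1)^{\chi\cdot n}e^{\pi i(\tau[a+4n]/8+(a+4n)\cdot z)}.$$
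Up to sign these depend only on $a,b$ modulo $4$. In a product of two series, replace the summation variables $p,q$ by $p+q$ and $p-q$. This gives
$$[\vartheta(z+w),\vartheta(z-w)]^\chi_{a,b}=\psi^\chi_a(z)\,\psi^\chi_b(w). \tag{9}$$

The functions $\psi^0_{2\sigma}$, $\sigma\in\{0,1\}^g$, are the second order theta functions, and they have no common zero. Up to a nowhere vanishing factor, $\psi^\chi_{\rho+2\sigma}(z)$ equals $\psi^0_{2\sigma}(z+(\tau\rho+\chi)/4)$. So for all $\chi,\rho\in\{0,1\}^g$ there is $a\equiv\rho\pmod2$ with $\psi_a^\chi(0)\ne0$.

By (9), *Riemann's quadrics*
$$[X,X]^\chi_{a,b}[t,t]^\chi_{a',b'}-[X,X]^\chi_{a,a'}[t,t]^\chi_{b,b'}$$
vanish on $A'$, for $a,b,a',b'\in\{0,1,2,3\}^g$ congruent modulo $2$. They generate its ideal. Indeed, taking $a'=b'$ with $\psi^\chi_{a'}(0)\ne0$ reduces every quadric to a combination of $8^g$ brackets. These restrict to nonzero multiples of the linearly independent functions $\psi_a^\chi$.

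### The addition law

A *chart* is a choice of an index $o\in(\mathbb Z/4)^g$ and, for each $\chi,\rho\in\{0,1\}^g$, a vector $a_{\chi\rho}\in\{0,1,2,3\}^g$ congruent to $\rho$ modulo $2$. Put
$$\kappa_{\chi\rho}=[t,t]^\chi_{a_{\chi\rho},a_{\chi\rho}},\qquad\kappa=\prod_{\chi,\rho}\kappa_{\chi\rho}.$$
For every $\tau$ some chart has $t_o\kappa\ne0$. Represent $u$ and $o$ in $\{0,1,2,3\}^g$, let $\rho\equiv u+o\pmod 2$, and define the polynomial
$$\Phi_u(X,Y)=2^{-g}\sum_\chi\frac{\kappa}{\kappa_{\chi\rho}}\,[X,X]^\chi_{u+o,\,a_{\chi\rho}}\,[Y,Y]^\chi_{u-o,\,a_{\chi\rho}}.$$
Then (9), summed over $\chi$, gives
$$\Phi_u(\vartheta(z),\vartheta(w))=\kappa\,\vartheta_u(z+w)\,\vartheta_o(z-w).$$

### Tangent vectors

Let $J(t)$ be the Jacobian matrix of Riemann's quadrics at $X=t$. Its entries are cubic in $t$. Its kernel is spanned by $t$ and the vectors $\partial_v\vartheta(0)$, so its rank is $4^g-g-1$ for every $\tau$.

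Choose $4^g-g-1$ rows and $4^g-g$ columns. Let $c$ be the vector of signed maximal minors of this submatrix, extended by zero. By Cramer's rule these vectors $c$ lie in the kernel and span it.

Call $x=(c_u-c_{-u})_u$ a *Cramer vector*. Under $u\mapsto-u$ the vector $t$ is even and $\partial_v\vartheta(0)$ is odd. So at each $\tau$ every Cramer vector has the form $\partial_v\vartheta(0)$, and the resulting $v$ span $V$.

### The equations

Given a chart and a Cramer vector $x$, let $\delta_x$ be the $\mathbb Q[t]$-linear derivation of $\mathbb Q[t][X]$ with
$$\delta_xX_u=\frac{d}{d\epsilon}\Phi_u(X,t+\epsilon x)\Big|_{\epsilon=0}.$$
For odd $m$ put $l_m(X)=\sum_{u\equiv m'\,(2)}i^{u\cdot m''-1}X_u$. Its coefficients are $\pm1$. For Cramer vectors $x_1,\dots,x_g$ define
$$f(z)=\sum_{n\ge0}\frac1{n!}\Big((z_1\delta_{x_1}+\dots+z_g\delta_{x_g})^n\,l_m\Big)\Big|_{X=t}\ \in\mathbb Q[t][[z]].$$
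Letting the chart, $m$ and the $x_i$ range over all choices, set
$$\begin{aligned}\mathcal F&=\{t_o\kappa\cdot(\text{a minor of size }5g-4\text{ of }\mathcal S(f))\},\\ \mathcal G&=\{t_o\kappa\cdot(\text{an entry of }\mathcal S(f))\}.\end{aligned} \tag{10}$$

Fix $\tau$. Charts with $t_o\kappa=0$ contribute only zeros, so take a chart with $t_o\kappa\ne0$. Write $x_i=\partial_{v_i}\vartheta(0)$ and $\phi=t_o\vartheta/\vartheta_o$, so that $\phi(0)=t$.

Differentiating the addition law in $w$ at $0$ gives $(\delta_{x_i}X_u)(\phi(z))=t_o\kappa\,\partial_{v_i}\phi_u(z)$. By Taylor's formula,
$$f(z)=-i\,t_o\,\frac{\theta_m(Wz)}{\vartheta_o(Wz)},\qquad W=t_o\kappa\,(v_1,\dots,v_g).$$
By Corollary 4.2, $\operatorname{rank}\mathcal S(f)\le r(A)$ for all choices, with equality for some choice. Theorem 1 now gives the zero sets of $\mathcal F$ and $\mathcal G$.

Each $\delta_x$ raises the total degree in $(t,X)$ by $5\cdot4^g-3g-3$. So a Taylor coefficient of $f$ of order $k\ge1$ is homogeneous of degree less than $5k\,4^g$. Also $\deg(t_o\kappa)=2\cdot4^g+1$. By (8), all degrees in (10) are less than $300g^44^g$. $\square$

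## 6. Proof of Theorem 4

Let $\operatorname{Kum}(z)=(\psi^0_{2\sigma}(z))_\sigma$ be the Kummer map. Call $(\alpha_1,\alpha_2,\alpha_3)\in V^3$ a *Fay triple* if the vectors
$$\operatorname{Kum}(\alpha_1-\alpha_2-\alpha_3),\quad \operatorname{Kum}(\alpha_2-\alpha_1-\alpha_3),\quad \operatorname{Kum}(\alpha_3-\alpha_1-\alpha_2)$$
are linearly dependent. We use three known results.

* If $A$ is a Jacobian and the $2\alpha_i$ lie on an Abel–Jacobi curve through $0$, then $(\alpha_1,\alpha_2,\alpha_3)$ is a Fay triple [Fay].
* If $A$ is indecomposable and has a Fay triple with $0,2\alpha_1,2\alpha_2,2\alpha_3$ distinct in $A$, then $A$ is a Jacobian [Kr, Theorem 1.2]. (The three Kummer points are then distinct.)
* $\overline{\mathcal J_g}$ consists exactly of the products of Jacobians [Ho].

Distinctness is not a closed condition, and we need it on every factor of $A$. We force it by prescribing three sums to be points of order two.

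Write $X\oplus Y$ for the vector $(\Phi_u(X,Y))_u$ in any chart, and put $X\ominus Y=X\oplus(Y_{-u})_u$. For $X=\vartheta(z)$ and $Y=\vartheta(w)$, these are multiples of $\vartheta(z+w)$ and $\vartheta(z-w)$, and each is nonzero for some chart. In the formulas below, each occurrence of $\oplus$ or $\ominus$ ranges independently over all charts.

Put $Q(X)=([X,X]^0_{2\sigma,2\sigma'})_{\sigma,\sigma'}$. By (9), $Q(\vartheta(z))=\operatorname{Kum}(z)\otimes\operatorname{Kum}(0)$.

Let $x=(x_1,x_2,x_3)$ be a triple of half-periods $x_k=(\tau\epsilon_k+\epsilon'_k)/2$, with $\epsilon_k,\epsilon'_k\in\{0,1\}^g$. Then $\vartheta(x_k)$ is a nonzero multiple of $t^{(k)}=(i^{u\cdot\epsilon'_k}\,t_{u+\epsilon_k})_u$.

Take $3g$ vectors of variables $P_{kj}\in\mathbb C^{4^g}$, for $1\le k\le3$ and $1\le j\le g$. Consider the following multihomogeneous polynomials.

1. Riemann's quadrics in each $P_{kj}$.
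2. For each $k$, the coordinates of $(\Sigma_k\oplus\Sigma_k)\wedge t^{(k)}$. Here $\Sigma_k=P_{k1}\oplus\dots\oplus P_{kg}$, bracketed along a fixed binary tree of depth $\lceil\log_2g\rceil$.
3. For any three $P,P',P''$ among the $P_{kj}$, the coordinates of
$$Q((P\ominus P')\ominus P'')\wedge Q((P'\ominus P)\ominus P'')\wedge Q((P''\ominus P)\ominus P').$$

Each has degree at most $e=8g$ in each $P_{kj}$. Put $d=(3g^2+1)e+1$. Multiply these polynomials by monomials, in all ways that give multidegree $(d,\dots,d)$.

Let $\mathcal M_x$ be the matrix whose rows are the coefficient vectors of these products. Its columns are indexed by the monomials of multidegree $(d,\dots,d)$, and a *maximal minor* is one that uses all columns. Each row is homogeneous in $t$. There are at most $4^{3g^2d}$ columns, so the maximal minors are homogeneous of degree $2^{O(g^5)}$.

**Lemma 6.1.** *All maximal minors of $\mathcal M_x$ vanish at $\tau$ if and only if there are $\alpha_{kj}\in V$ such that any three of them form a Fay triple and $2\sum_j\alpha_{kj}\equiv x_k\pmod{2L}$ for each $k$.*

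*Proof.* Modulo $2L$, such tuples are exactly the common zeros of the polynomials 1–3 in $(\mathbb P^{4^g-1})^{3g}$. Evaluating all monomials at a common zero gives a nonzero kernel vector of $\mathcal M_x$.

Suppose there is no common zero. Let $\mathcal L=\mathcal O(1,\dots,1)$ on the abelian variety $(A')^{3g}$, which has dimension $n=3g^2$. The ideal generated by 2 and 3 contains $n+1$ sections of $\mathcal L^e$ with no common zero.

Their Koszul complex, twisted by $\mathcal L^d$, is exact. Its terms are sums of ample line bundles, so they have no higher cohomology. Hence $H^0(\mathcal L^{d-e})^{n+1}\to H^0(\mathcal L^d)$ is surjective.

Since $A'$ is projectively normal and its ideal is generated by Riemann's quadrics, the rows of $\mathcal M_x$ span all polynomials of multidegree $(d,\dots,d)$. So some maximal minor is nonzero. $\square$

*Proof of Theorem 4.* Let $\tau\in\mathcal J_g$, and let $C\subset A$ be an Abel–Jacobi curve through $0$. By Jacobi inversion, each $x_k$ is a sum in $A$ of $g$ points of $C$. Lift these points to vectors $2\alpha_{kj}\in V$ with sum exactly $x_k$. By Fay's theorem and Lemma 6.1, all maximal minors vanish at $\tau$. By continuity they vanish on $\overline{\mathcal J_g}$.

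Now let $\tau\notin\overline{\mathcal J_g}$. Then $A=A_1\times A_2$ as a polarized variety, with $A_1$ indecomposable and not a Jacobian; $A_2$ may be zero. Choose $x$ so that the images of $x_1,x_2,x_3$ in $A_1[2]$ are linearly independent over $\mathbb F_2$.

Suppose all maximal minors of $\mathcal M_x$ vanish, and take $\alpha_{kj}$ as in Lemma 6.1. The images of the $2\alpha_{kj}$ in $A_1$ generate an abelian group containing $(\mathbb Z/2)^3$. Such a group cannot be generated by two elements. So three of these images are distinct and nonzero.

The Kummer map of $A$ is, projectively, the tensor product of those of $A_1$ and $A_2$. Contract the linear dependence for the corresponding Fay triple with a functional that is nonzero on its three $A_2$-factors. This shows that the triple projects to a Fay triple for $A_1$. By Krichever's theorem $A_1$ is a Jacobian, a contradiction. $\square$

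We do not know whether modular forms of weight polynomial in $g$ also suffice to cut out $\overline{\mathcal J_g}$ along $\mathcal D_g$.
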